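\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Ind}{\operatorname{Ind}}

\begin{document}

\title{Primitivity of full group $C^*$-algebras via trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a countable group with a non-elementary action on a tree in which some segment has finite stabilizer. We show that the full group $C^*$-algebra $C^*(G)$ is primitive if and only if $G$ has no non-trivial finite normal subgroup. When this holds, a unitary representation of $G$ in general position is irreducible and faithful on $C^*(G)$, and the same is true for finite direct products of such groups. In particular $C^*(F_2\times F_2)$ is primitive, which answers a question of B\'edos and Omland. So is $C^*(G_1*G_2)$ for all non-trivial countable groups $G_1,G_2$ that are not both of order two. We also treat amenable extensions. Finally, we decide primitivity for groups with infinitely many ends, right-angled Artin groups and cubulated hyperbolic groups.
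\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a countable discrete group and let $C^*(G)$ be its full $C^*$-algebra. This paper is concerned with the question of when $C^*(G)$ is \emph{primitive}, that is, when it has a faithful irreducible representation. Equivalently, we ask for one irreducible unitary representation of $G$ that weakly contains all the others. A necessary condition is that $G$ be \emph{ICC}, meaning that every conjugacy class other than $\{1\}$ is infinite. It is not sufficient, since a non-trivial group with property (T) has a non-trivial central projection in $C^*(G)$.

The first examples were the non-abelian free groups, due to Yoshizawa \cite{Yo} and Choi \cite{Ch}. Murphy \cite{Mu} treated amenable ICC groups and free products of a free group with an amenable group, and de la Harpe \cite{dlH} asked for further examples. B\'edos and Omland \cite{BO1,BO2} settled ${\rm PSL}_2(\Z)$ and free products of amenable groups. Dykema and Torres-Ayala \cite{DT} settled free products of residually finite dimensional $C^*$-algebras, and Torres-Ayala \cite{TA} gave conditions for amalgams of finite dimensional $C^*$-algebras. To our knowledge, the problem has remained open for free products of arbitrary groups, and even for closed surface groups.

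B\'edos and Omland also raised the case of $F_2\times F_2$. Here $C^*(G)$ is the maximal tensor product of two copies of $C^*(F_2)$. The minimal tensor product is primitive, so a positive solution of Connes' embedding problem would have answered their question, by a theorem of Kirchberg \cite{Ki}. However, the two tensor products are now known to differ \cite{JNVWY}.

\medskip

A finite dimensional analogue of our results appears in the work of Buchanan, Dimitrov, Grace, Paquette, Wehlau and Xu \cite{BDGPWX} on free products of semisimple algebras. They view a module as a representation of a quiver without relations. The factors sit at the sources, and the arrows identify the underlying spaces. The arrows can then be moved freely, and moving them into general position merges the constituents of a module into one simple module, provided that the constituents are sufficiently linked. We prove a similar statement for unitary representations, with a Bass--Serre tree in place of the quiver. In \cite{BDGPWX} the linking is measured by the Euler form. We have no dimension vectors, so we construct the link by hand: we move the arrows of one orbit, far from a base vertex, so that a prescribed group element carries one representation into another. This is done in Proposition \ref{prop:link}.

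\medskip

We call a group \emph{admissible} if it has a non-elementary action on a tree in which some segment has trivial stabilizer. Nothing is assumed about the vertex and edge groups. Our main theorem says that if $G$ is a finite direct product of admissible groups, then a unitary representation of $G$ in general position is irreducible and faithful on $C^*(G)$; see Theorem \ref{thm:main}. Direct products can be handled because the link commutes with every operator that commutes with the two representations being linked.

\medskip

Next, we prove that $C^*(G)$ is primitive whenever $G$ has an admissible normal subgroup with trivial centralizer and amenable quotient; see Theorem \ref{thm:ext}.

\medskip

Finally, we apply these results to free products and to $F_2\times F_2$. We also show that the ICC condition characterizes primitivity among groups with infinitely many ends, right-angled Artin groups and cubulated hyperbolic groups. The last class contains the groups of closed hyperbolic surfaces and closed hyperbolic $3$-manifolds. We do not obtain a characterization for arbitrary groups.

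\medskip

Several of our tools come from elsewhere. Moving the arrows of a splitting is known to geometers as bending \cite{JM}, and it is combined with Baire's theorem in \cite{DT}. The positive definite kernels we use are Haagerup's \cite{Ha}. Travelling far along a tree and then reconnecting is modelled on arguments for permutation actions \cite{FLMS,AG}. Inducing from a normal subgroup follows \cite{BO1,BO2}.

\section{Some facts about trees}

Throughout, groups are countable, Hilbert spaces are separable, and inner products are linear in the first variable. Representations are unitary, and \emph{faithful} means faithful on $C^*(G)$. Trees are simplicial and groups act without inversions. A \emph{segment} is a finite geodesic, and its \emph{stabilizer} is its pointwise stabilizer. A hyperbolic element $\gamma$ has an axis $\Lambda_\gamma$ and a translation length $\ell(\gamma)\ge1$. We refer to \cite{Se} for background.

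\begin{definition}
An action of $G$ on a tree $T$ is \emph{non-elementary} if there is no proper invariant subtree, no end is fixed, and $T$ is neither a point nor a line. A segment is \emph{free} if its stabilizer is trivial. The group $G$ is \emph{admissible} if it has a non-elementary action with a free segment.
\end{definition}

We use two standard properties of non-elementary actions. First, $T$ is the convex hull of any orbit and has no leaves. Hence $T$ is countable, and no orbit stays within bounded distance of a line. Second, every segment lies in the axis of some hyperbolic element; see \cite[Section 4]{Pa}.

An admissible group has no non-trivial finite normal subgroup, because the fixed subtree of such a subgroup is invariant and hence equals $T$. There is the following converse.

\begin{lemma}\label{lem:free}
Suppose that $G$ has a non-elementary action in which some segment has finite stabilizer. If $G$ has no non-trivial finite normal subgroup, then $G$ is admissible.
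\end{lemma}

\begin{proof}
Choose a segment $\tau=[p,q]$ of positive length whose stabilizer $S$ has the least possible order. Then $S$ fixes every segment containing $\tau$, so it fixes the half-tree $Z=\{z:\tau\subseteq[p,z]\}$. Let $\gamma$ be a hyperbolic element whose axis contains $\tau$ and which translates from $q$ towards $p$. The half-trees $\gamma^nZ$ increase and exhaust $T$. Given $g\in G$, the group $\gamma^nS\gamma^{-n}$ therefore fixes both $\tau$ and $g\tau$ for large $n$, so it lies in $S\cap gSg^{-1}$. Comparing orders gives $gSg^{-1}=S$. Thus $S$ is normal, and hence trivial.
\end{proof}

\begin{definition}
A hyperbolic element $\gamma$ is \emph{rigid} if $\Lambda_\gamma$ contains a free segment. We write $E(\gamma)$ for the setwise stabilizer of $\Lambda_\gamma$.
\end{definition}

By the second property above, every admissible group has rigid elements.

\begin{lemma}\label{lem:overlap}
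Let $\gamma$ be rigid, with axis $\Lambda$.
\begin{enumerate}
\item There is an integer $D$ such that every subsegment of $\Lambda$ of length $D$ is free, and such that $h\in E(\gamma)$ whenever $h\Lambda\cap\Lambda$ contains a segment of length $D$.
\item We have $E(\gamma)=\{h:h\gamma h^{-1}=\gamma^{\pm1}\}$, and this group acts faithfully on $\Lambda$. The centralizer of $\gamma$ is the infinite cyclic group of translations in $E(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau\subset\Lambda$ be a free segment of length $r$, and put $\ell=\ell(\gamma)$ and $D=r+2\ell$. A subsegment of $\Lambda$ of length $r+\ell$ contains some $\gamma^n\tau$, so it is free. If $h\Lambda\cap\Lambda$ contains a segment of length $D$, then $\gamma$ agrees with one of $h\gamma^{\pm1}h^{-1}$ on a subsegment of length $r+\ell$. These two elements are then equal, and so $h\Lambda=\Lambda$. This proves (1) and the formula in (2). The action of $E(\gamma)$ on $\Lambda$ is faithful because $\tau$ is free, and the last assertion follows.
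\end{proof}

\section{Linking two representations}

In this section $G$ is admissible, $T$ is a tree as in the definition, and $o$ is a fixed vertex.

\subsection{Moving the arrows}
Let $\Pi$ be a representation of $G$, let $e$ be an edge, and let $u$ be a self-adjoint unitary commuting with $\Pi(G_e)$. For an edge $f=he$ put $u_f=\Pi(h)u\Pi(h)^*$, which does not depend on the choice of $h$. For $f\notin Ge$ put $u_f=1$.

\begin{lemma}\label{lem:bend}
For $h\in G$, let $f_1,\ldots,f_n$ be the edges of $[o,ho]$ in order, starting from $o$. Then
\begin{equation}\label{eq:theta}
\theta(h)=u_{f_1}\cdots u_{f_n}\Pi(h)
\end{equation}
defines a representation of $G$.
\end{lemma}

\begin{proof}
Let $c(x,y)$ be the ordered product of the $u_f$ along $[x,y]$. Since $u_f^2=1$, we have $c(x,y)c(y,z)=c(x,z)$. Also $\Pi(h)c(x,y)\Pi(h)^*=c(hx,hy)$. Therefore
$$\theta(h)\theta(h')=c(o,ho)\,c(ho,hh'o)\,\Pi(hh')=\theta(hh').\qedhere$$
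\end{proof}

\begin{example}
Let $G=G_1*\cdots*G_m$ act on the tree whose quotient is a star, with the trivial group at the centre and the $G_i$ at the tips. Let $e$ join a central vertex $o$ to the vertex fixed by $G_i$. Then $\theta=u\Pi u$ on $G_i$, and $\theta=\Pi$ on the other factors. When the factors are finite, this amounts to composing with $u$ the arrows of the $i$-th cluster of the quiver of \cite[Section 2]{BDGPWX}.
\end{example}

\subsection{The link}
By \cite[Theorem 5.1]{BDGPWX}, there are dimension vectors for which no position of the arrows gives a simple module. In our setting, we enlarge the representation before moving the arrows.

For $0<t<1$, the kernel $t^{d(x,y)}$ on the vertices of $T$ is positive definite; see \cite{Ha} and \cite[Appendix C]{BHV}. Hence there is a Hilbert space $K$, densely spanned by unit vectors $v_x$ with $\langle v_x,v_y\rangle=t^{d(x,y)}$. It carries a representation $\rho$ with $\rho(h)v_x=v_{hx}$. For a Hilbert space $V$ and $i=1,2$, we write $(\xi\otimes k)_i$ for the vector $\xi\otimes k$ in the $i$-th summand of
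$$V\otimes(K\oplus K)=(V\otimes K)\oplus(V\otimes K).$$
The maps $j_i\xi=(\xi\otimes v_o)_i$ are isometries with orthogonal ranges.

\begin{proposition}\label{prop:link}
Let $F\subset G$ be finite, let $\varepsilon>0$, and let $\gamma_0$ be rigid. There are $t\in(0,1)$ and a conjugate $\gamma$ of $\gamma_0$ such that the following holds for all large $M$, with $g=\gamma^M$. For any two representations $\pi_1,\pi_2$ of $G$ on the same space $V$, there is a representation $\theta$ on $V\otimes(K\oplus K)$ such that:
\begin{enumerate}
\item $\|\theta(s)j_i-j_i\pi_i(s)\|\le\varepsilon$ for $s\in F$ and $i=1,2$;
\item $\|\theta(g)j_2-j_1\pi_2(g)\|\le\varepsilon$;
\item $\theta(G)\subset\mathcal A\,\overline\otimes\,B(K\oplus K)$, where $\mathcal A$ is the von Neumann algebra generated by $\pi_1(G)$ and $\pi_2(G)$;
\item if $[o,ho]$ contains no translate of a subsegment of $\Lambda_\gamma$ of length at least $M/2$, then $j_1^*\theta(h)j_2=j_2^*\theta(h)j_1=0$.
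\end{enumerate}
\end{proposition}

\begin{proof}
Choose $t$ so close to $1$ that $\|v_{so}-v_o\|\le\varepsilon$ for all $s\in F$. Since the orbit of $o$ does not stay close to $\Lambda_{\gamma_0}$, there is a conjugate $\gamma$ of $\gamma_0$ whose axis $\Lambda$ is at a distance $L\ge1$ from $o$ with $3t^L\le\varepsilon$. Let $D$ be given by Lemma \ref{lem:overlap}. Take any $M$ such that $M/2\ge D+L$ and $M/2>d(o,so)$ for all $s\in F$.

Put $y_1=o$ and $y_2=go$, and let $p_i$ be the projection of $y_i$ on $\Lambda$. The segment $[y_1,y_2]$ is the concatenation of $[y_1,p_1]$, $[p_1,p_2]$ and $[p_2,y_2]$, whose lengths are $L$, $M\ell(\gamma)$ and $L$. Let $e$ be an edge containing the midpoint of $[p_1,p_2]$, and put $C=G_e$.

For $i=1,2$, let $\sigma_i$ be the oriented segment that starts with $e$, follows $\Lambda$ to $p_i$, and ends with the first edge of $[p_i,y_i]$. Its part in $\Lambda$ has length at least $M/2$, so $\sigma_i$ is free. Define
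$$w_i=\frac{v_{y_i}-t^Lv_{p_i}}{\sqrt{1-t^{2L}}}.$$
This is a unit vector with $\langle w_i,v_{y_i}\rangle=\sqrt{1-t^{2L}}$, so that
\begin{equation}\label{eq:close}
\|w_i-v_{y_i}\|\le\sqrt2\,t^L.
\end{equation}

For an edge $f$ and a vertex $z$, let $[f,z]$ denote the geodesic whose first edge is $f$ and whose last vertex is $z$. If $[e,z]$ does not begin with $\sigma_i$, then $[z,y_i]$ passes through $p_i$. In that case $d(z,y_i)=d(z,p_i)+L$, and $\langle w_i,v_z\rangle=0$. Translating by $h\in G$, we get
\begin{equation}\label{eq:orth}
\langle\rho(h)w_i,v_z\rangle=0\quad\text{unless $[he,z]$ begins with $h\sigma_i$.}
\end{equation}

\medskip

\emph{Construction of $\theta$.} Let $1\ne c\in C$. The geodesic $[e,cy_i]$ begins with $c\sigma_i\ne\sigma_i$, and $[e,cp_i]$ is shorter than $\sigma_i$. By \eqref{eq:orth}, $w_i$ is orthogonal to $\rho(c)w_i$. Thus $(\rho(c)w_i)_{c\in C}$ is an orthonormal family.

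Let $\Pi=(\pi_1\otimes\rho)\oplus(\pi_2\otimes\rho)$, and let $W_i$ be the orthogonal sum of the subspaces $(V\otimes\rho(c)w_i)_i$ for $c\in C$. The formula
$$S\big(\pi_2(c)\xi\otimes\rho(c)w_2\big)_2=\big(\pi_1(c)\xi\otimes\rho(c)w_1\big)_1\qquad(c\in C,\ \xi\in V)$$
defines a unitary $S:W_2\to W_1$ that commutes with $\Pi(C)$. Let $u$ be $S$ on $W_2$, $S^*$ on $W_1$, and the identity on $(W_1\oplus W_2)^\perp$. Then $u$ is a self-adjoint unitary commuting with $\Pi(C)$, and we define $\theta$ by \eqref{eq:theta}. Both $u$ and $\Pi(G)$ commute with $\mathcal A'\otimes1$, which proves (3).

For $f=he$, the operator $u_f$ is the identity on the orthogonal complement of $\Pi(h)(W_1\oplus W_2)$. So \eqref{eq:orth} gives, for every edge $f$ and vertex $z$,
\begin{equation}\label{eq:fix}
\text{$u_f$ fixes $(V\otimes v_z)_i$ pointwise, unless $[f,z]$ begins with a translate of $\sigma_i$.}
\end{equation}

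\medskip

\emph{Proof of (1) and (4).} Let $h$ be as in (4). For each edge $f$ of $[o,ho]$, the geodesic $[f,ho]$ lies in $[o,ho]$, so it contains no translate of $\sigma_1$ or $\sigma_2$. By \eqref{eq:theta} and \eqref{eq:fix},
$$\theta(h)j_i\xi=(\pi_i(h)\xi\otimes v_{ho})_i.$$
This proves (4). It applies to every $h\in F$, and then (1) follows from the choice of $t$.

\medskip

\emph{Proof of (2).} We claim that if $f\ne e$ is an edge of $[e,y_i]$, then $u_f$ fixes $(V\otimes v_{y_i})_i$ pointwise. Write $\sigma_i=(x_0,\ldots,x_k)$ and $[e,y_i]=(x_0,\ldots,x_{k-1+L})$. Thus $x_0,\ldots,x_{k-1}$ lie on $\Lambda$, the vertex $x_k$ does not, and $k-1\ge M/2$. Let $f=(x_a,x_{a+1})$, where $a\ge1$.

If the claim fails, then \eqref{eq:fix} gives $h\in G$ with $hx_r=x_{r+a}$ for $0\le r\le k$. In particular $a<L$. Now $h\Lambda\cap\Lambda$ contains $[x_a,x_{k-1}]$, whose length is at least $M/2-L\ge D$. By Lemma \ref{lem:overlap}, $h\Lambda=\Lambda$. But $x_{k-a}\in\Lambda$, while $hx_{k-a}=x_k\notin\Lambda$. This contradiction proves the claim.

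Let $\xi$ be a unit vector and put $\xi'=\pi_2(g)\xi$. To compute $\theta(g)j_2\xi$, we apply to $(\xi'\otimes v_{y_2})_2$ the operators $u_f$ along the path from $y_2$ to $y_1$. By the claim, the edges before $e$ leave this vector unchanged. The operator $u_e=u$ sends $(\xi'\otimes w_2)_2$ to $(\xi'\otimes w_1)_1$. By \eqref{eq:close}, it sends our vector to within $2\sqrt2\,t^L\le\varepsilon$ of $(\xi'\otimes v_{y_1})_1=j_1\xi'$. The remaining operators are unitaries that fix $j_1\xi'$, again by the claim. This proves (2).
\end{proof}

\section{Representations in general position}

Fix an infinite dimensional Hilbert space $H$. Let $\Rep(G)$ be the set of representations of $G$ on $H$, with the topology of pointwise strong convergence. This is a Polish space on which the unitary group of $H$ acts by conjugation. We say that a property holds \emph{in general position} if it holds on a dense $G_\delta$ subset. By Baire's theorem, countably many such properties hold simultaneously in general position.

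\begin{lemma}\label{lem:approx}
Let $\mathcal U$ be a neighbourhood of $\pi\in\Rep(G)$. There are a finite set $F\subset G$ and $\varepsilon>0$ with the following property. Suppose that $\theta$ is a representation on a space $H'$, and that $j:H\to H'$ is an isometry with $\|\theta(s)j-j\pi(s)\|\le2\varepsilon$ for $s\in F$. Then, for every finite set $X\subset H$, there is a unitary $U:H\to H'$ that agrees with $j$ on $X$ and satisfies $U^*\theta U\in\mathcal U$.
\end{lemma}

\begin{proof}
Choose $F$, $\varepsilon$ and a finite set $Y$ of unit vectors such that $\mathcal U$ contains every $\pi'$ with $\|\pi'(s)\xi-\pi(s)\xi\|\le2\varepsilon$ for all $s\in F$ and $\xi\in Y$. Any unitary that agrees with $j$ on the span of $X\cup Y\cup\pi(F)Y$ will do.
\end{proof}

\begin{lemma}\label{lem:faithful}
For every group $G$, a representation in general position has a dense orbit in $\Rep(G)$ and is faithful.
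\end{lemma}

\begin{proof}
Let $\omega$ be the direct sum of a countable dense subset of $\Rep(G)$. By Lemma \ref{lem:approx}, the representations equivalent to $\omega$ are dense. So the set of points with dense orbit is dense. It is a $G_\delta$, being the intersection of the saturations of countably many open sets. If $0\ne a\in C^*(G)$, then $\{\pi:\pi(a)=0\}$ is a proper closed invariant subset, and so it contains no point with dense orbit.
\end{proof}

\begin{lemma}\label{lem:product}
Let $G=G_1\times\cdots\times G_m$ with each $G_l$ admissible. Let $\pi\in\Rep(G)$, let $F\subset G$ be finite, let $\varepsilon>0$, and let $\xi,\eta\in H$ be unit vectors. There are a representation $\theta$ on a space $H'$, isometries $\iota_1,\iota_2:H\to H'$ with orthogonal ranges, and $g\in G$, such that
$$\|\theta(s)\iota_i-\iota_i\pi(s)\|\le\varepsilon\quad(s\in F,\ i=1,2),\qquad\|\theta(g)\iota_2\xi-\iota_1\eta\|\le\varepsilon.$$
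\end{lemma}

\begin{proof}
Put $V=H\otimes H$, $\pi_1=\pi\otimes1$ and $\pi_2=1\otimes\pi$. Let $\mathcal A_l$ be the von Neumann algebra generated by $\pi_1(G_l)$ and $\pi_2(G_l)$. The algebras $\mathcal A_1,\ldots,\mathcal A_m$ commute with one another.

Apply Proposition \ref{prop:link} to each $G_l$, with the restrictions of $\pi_1$ and $\pi_2$, the projection of $F$, and the constant $\varepsilon/m$. We obtain $g_l\in G_l$, a space $K_l'$ with orthonormal vectors $k_{l,1},k_{l,2}$ (the two copies of $v_o$), and a representation $\theta_l$ on $V\otimes K_l'$. Let $\theta_l$ act on
$$H'=V\otimes K_1'\otimes\cdots\otimes K_m'$$
through $V$ and $K_l'$. By part (3) of the proposition, the $\theta_l$ commute. They therefore define a representation $\theta$ of $G$.

Put $g=(g_1,\ldots,g_m)$, and let $J_i\zeta=\zeta\otimes k_{1,i}\otimes\cdots\otimes k_{m,i}$ for $\zeta\in V$. Applying parts (1) and (2) to one factor at a time gives
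$$\|\theta(s)J_i-J_i\pi_i(s)\|\le\varepsilon\quad(s\in F),\qquad\|\theta(g)J_2-J_1\pi_2(g)\|\le\varepsilon.$$
For $\zeta\in H$, define $\iota_1\zeta=J_1(\zeta\otimes\pi(g)\xi)$ and $\iota_2\zeta=J_2(\eta\otimes\zeta)$. The first required inequality is immediate. The second holds because $J_1\pi_2(g)(\eta\otimes\xi)=\iota_1\eta$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
Let $G$ be a direct product of finitely many admissible groups.
\begin{enumerate}
\item A representation of $G$ in general position is irreducible and faithful, and has a dense orbit in $\Rep(G)$.
\item The algebra $C^*(G)$ is primitive.
\end{enumerate}
\end{theorem}

\begin{proof}
For unit vectors $\xi,\eta\in H$, consider the open set
$$\mathcal O_{\xi,\eta}=\{\pi\in\Rep(G):|\langle\pi(g)\xi,\eta\rangle|>1/3\text{ for some }g\in G\}.$$
We show that it is dense. Let $\mathcal U$ be a neighbourhood of some $\pi$, and take $F$ and $\varepsilon<1/3$ as in Lemma \ref{lem:approx}. Let $\theta,\iota_1,\iota_2,g$ be given by Lemma \ref{lem:product}. For each complex number $z$ of modulus one,
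\begin{equation}\label{eq:jz}
j_z=(\iota_1+z\iota_2)/\sqrt2
\end{equation}
is an isometry with $\|\theta(s)j_z-j_z\pi(s)\|\le2\varepsilon$ for $s\in F$.

The function $z\mapsto\langle\theta(g)j_z\xi,j_z\eta\rangle$ is a trigonometric polynomial. Its coefficient of $z$ is $\frac12\langle\theta(g)\iota_2\xi,\iota_1\eta\rangle$, which has modulus at least $(1-\varepsilon)/2>1/3$. So the function has modulus greater than $1/3$ at some $z$. Lemma \ref{lem:approx}, with $j=j_z$ and $X=\{\xi,\eta\}$, now gives a point of $\mathcal U\cap\mathcal O_{\xi,\eta}$.

Let $\Xi$ be a countable dense subset of the unit sphere of $H$. In general position, $\pi$ lies in $\mathcal O_{\xi,\eta}$ for all $\xi,\eta\in\Xi$. Suppose that such a $\pi$ has a closed invariant subspace $H_0\ne0,H$. Choose $\xi,\eta\in\Xi$ within $1/10$ of unit vectors of $H_0$ and $H_0^\perp$, respectively. Then $|\langle\pi(g)\xi,\eta\rangle|\le1/5$ for all $g$, which is a contradiction. Hence $\pi$ is irreducible. Together with Lemma \ref{lem:faithful}, this proves (1), and (2) follows.
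\end{proof}

\begin{corollary}\label{cor:tree}
Suppose that $G$ has a non-elementary action on a tree in which some segment has finite stabilizer. The following are equivalent.
\begin{enumerate}
\item $C^*(G)$ is primitive.
\item $G$ is ICC.
\item $G$ has no non-trivial finite normal subgroup.
\end{enumerate}
\end{corollary}

\begin{proof}
The sum of a finite conjugacy class other than $\{1\}$ is a central element of $C^*(G)$ that is not a scalar. It acts as a scalar in every irreducible representation. So (1) implies (2), for any group, and clearly (2) implies (3). Finally, (3) implies (1) by Lemma \ref{lem:free} and Theorem \ref{thm:main}.
\end{proof}

\section{Extensions of admissible groups}

In this section $N$ is an admissible group, with tree $T$ and base vertex $o$. We first show that outer automorphisms of $N$ move the representations in general position.

We need two published results. By \cite[Theorem 2.1]{MO}, a group with a minimal action on a tree that fixes no end, and in which some segment has finite stabilizer, is virtually cyclic or acylindrically hyperbolic. Thus $N$ is acylindrically hyperbolic. An automorphism $\alpha$ is \emph{commensurating} if, for every $x$, some non-zero power of $\alpha(x)$ is conjugate to a non-zero power of $x$. By \cite{AMS}, every commensurating automorphism of an acylindrically hyperbolic group without non-trivial finite normal subgroups is inner.

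\begin{lemma}\label{lem:outer}
Let $\alpha$ be an automorphism of $N$ that is not inner. There is a rigid element $\gamma$ such that either $\alpha(\gamma)$ is elliptic, or the intersections $\Lambda_{\alpha(\gamma)}\cap h\Lambda_\gamma$, for $h\in N$, have bounded length.
\end{lemma}

\begin{proof}
Suppose that there is no such element. We show that $\alpha$ is commensurating, which is a contradiction.

First, $\alpha(\gamma)$ is conjugate to $\gamma^{\pm1}$ for every rigid $\gamma$. To see this, we may assume by Lemma \ref{lem:overlap} that $\gamma$ generates its centralizer. Some conjugate $\delta$ of $\alpha(\gamma)$ has an axis that shares a segment of length $D+\ell(\delta)$ with $\Lambda_\gamma$. Then $\delta\in E(\gamma)$. As $\delta$ has infinite order, it is a power of $\gamma$. The element $\delta$ also generates its own centralizer, and that centralizer contains $\gamma$. Hence $\delta=\gamma^{\pm1}$.

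Now fix a rigid $\gamma$, and write $\Lambda$, $\ell$ and $E$ for $\Lambda_\gamma$, $\ell(\gamma)$ and $E(\gamma)$. Composing $\alpha$ with an inner automorphism, we may assume that $\alpha(\gamma)=\gamma^\nu$ with $\nu=\pm1$. Then $\alpha(E)=E$. An element of $E$ is either rigid or of order at most two, so it remains to consider elements $x\notin E$.

We begin with an observation. Let $y\notin E$, and put $g=\gamma^ay$ with $|a|$ large. By Lemma \ref{lem:overlap}, the projections of $y\Lambda$ and $y^{-1}\Lambda$ on $\Lambda$ are bounded. Hence the projections of $g^{-1}\Lambda=y^{-1}\Lambda$ and $g\Lambda=\gamma^ay\Lambda$ are joined by a segment $I\subset\Lambda$ of length at least $|a|\ell-B$, where $B$ does not depend on $a$. Orient an edge $f$ of $I$ in the direction of $\gamma^a$. Then $g\Lambda$ lies in front of $f$ and $g^{-1}\Lambda$ lies behind it. So $gf$ is in front of $f$, and $f$ is behind $gf$. It follows that $g$ is hyperbolic, that its axis contains $I$, and that it translates along $I$ in the direction of $\gamma^a$. In particular $g$ is rigid. Enlarging $B$, we also have $\ell(g)\le|a|\ell+B$.

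Apply this to $g=\gamma^ax$ and $\alpha(g)=\gamma^{\nu a}\alpha(x)$, with $a>0$ large, and call the resulting segments $I$ and $I'$. By the first step, $h\alpha(g)h^{-1}=g^{\pm1}$ for some $h$, so $hI'\subset\Lambda_g$. The segments $g^iI$ cover $\Lambda_g$ apart from gaps of length at most $2B$. Since $a$ is large, $hI'$ shares a segment of length $D$ with some $g^iI$. Replacing $h$ by $g^{-i}h$, we may assume that $i=0$. Then $h\in E$, say $h\gamma h^{-1}=\gamma^\kappa$. Comparing the directions of translation along $I\cap hI'$ gives
$$\gamma^{\kappa\nu a}\,h\alpha(x)h^{-1}=h\alpha(g)h^{-1}=(\gamma^ax)^{\kappa\nu}.$$
Thus $h\alpha(x)h^{-1}$ equals $x$ if $\kappa\nu=1$, and equals $\gamma^ax^{-1}\gamma^{-a}$ if $\kappa\nu=-1$. So $\alpha$ is commensurating.
\end{proof}

\begin{proposition}\label{prop:outer}
Let $\alpha$ be an automorphism of $N$ that is not inner. If $\pi\in\Rep(N)$ is in general position, then $\pi\circ\alpha$ is not equivalent to $\pi$.
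\end{proposition}

\begin{proof}
Fix a unit vector $\xi$. For a unit vector $\eta$, let $\mathcal P_\eta$ be the open set of all $\pi$ such that
$$|\langle\pi(g)\xi,\xi\rangle-\langle\pi(\alpha(g))\eta,\eta\rangle|>1/3\quad\text{for some }g\in N.$$
Suppose that $\pi(\alpha(g))U=U\pi(g)$ for a unitary $U$ and all $g$. Then $\pi\notin\mathcal P_\eta$ whenever $\|\eta-U\xi\|\le1/10$. Letting $\eta$ run through a countable dense subset of the sphere, we see that it suffices to prove that each $\mathcal P_\eta$ is dense.

Let $\mathcal U$ be a neighbourhood of some $\pi$, and take $F$ and $\varepsilon<1/3$ as in Lemma \ref{lem:approx}. Carry out the construction of Lemma \ref{lem:product} with $m=1$ and the pair $(\xi,\xi)$, taking for $\gamma_0$ the element of Lemma \ref{lem:outer}. Then $g=\gamma^M$, where the conjugate $\gamma$ also satisfies the conclusion of that lemma, and $M$ may be as large as we wish.

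If $\alpha(\gamma)$ is elliptic, the length of $[o,\alpha(g)o]$ is bounded independently of $M$. Otherwise, this segment consists of a part of $\Lambda_{\alpha(\gamma)}$ and two pieces whose lengths do not depend on $M$. In both cases, Proposition \ref{prop:link}(4) applies to $h=\alpha(g)$ once $M$ is large. With $j_z$ as in \eqref{eq:jz}, it follows that $\langle\theta(\alpha(g))j_z\eta,j_z\eta\rangle$ does not depend on $z$.

On the other hand, the coefficient of $z$ in $\langle\theta(g)j_z\xi,j_z\xi\rangle$ has modulus greater than $1/3$. The two expressions therefore differ by more than $1/3$ for some $z$, and Lemma \ref{lem:approx} gives a point of $\mathcal U\cap\mathcal P_\eta$.
\end{proof}

\begin{theorem}\label{thm:ext}
Let $N$ be an admissible normal subgroup of $G$. If $G/N$ is amenable and the centralizer of $N$ in $G$ is trivial, then $C^*(G)$ is primitive.
\end{theorem}

\begin{proof}
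Conjugation by an element of $G\setminus N$ is not an inner automorphism of $N$. By Theorem \ref{thm:main} and Proposition \ref{prop:outer}, there is a faithful irreducible representation $\pi$ of $N$ whose conjugates, indexed by $G/N$, are pairwise inequivalent. The restriction of $\Ind_N^G\pi$ to $N$ is the direct sum of these conjugates, and $G$ permutes the summands transitively. Hence $\Ind_N^G\pi$ is irreducible.

Let $\omega$ be any representation of $G$, and write $\prec$ for weak containment. Amenability of $G/N$ and continuity of induction \cite[Appendices F and G]{BHV} give
$$\omega\prec\omega\otimes\ell^2(G/N)\cong\Ind_N^G(\omega|_N)\prec\Ind_N^G\pi.$$
So $\Ind_N^G\pi$ is faithful.
\end{proof}

\section{Free products and other examples}

We now apply the preceding results, beginning with free products.

\begin{theorem}\label{thm:freeprod}
\
\begin{enumerate}
\item If $G_1$ and $G_2$ are non-trivial groups, not both of order two, then $C^*(G_1*G_2)$ is primitive.
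\item The full $C^*$-algebra of any finite direct product of such free products is primitive. In particular, $C^*(F_2\times F_2)$ is primitive.
\item If $G$ is finitely generated and has infinitely many ends, then $C^*(G)$ is primitive if and only if $G$ has no non-trivial finite normal subgroup.
\end{enumerate}
\end{theorem}

\begin{proof}
The action of $G_1*G_2$ on its Bass--Serre tree is non-elementary, and every edge is free. So (1) and (2) follow from Theorem \ref{thm:main}. In (3), Stallings' theorem gives a non-trivial splitting over a finite subgroup. The action on the Bass--Serre tree is non-elementary because $G$ is not virtually cyclic, and Corollary \ref{cor:tree} applies.
\end{proof}

\begin{example}
Let $G$ be the free product of $m\ge2$ cyclic groups of order $k\ge2$, with $(m,k)\ne(2,2)$. States on $C^*(G\times G)$ describe the commuting operator strategies for two parties with $m$ measurements and $k$ outcomes. By Theorem \ref{thm:main}, there is an irreducible representation of $G\times G$ with dense orbit. Its vector states are dense among all states. So one irreducible family of commuting measurements approximates every such strategy.
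\end{example}

\begin{theorem}
Let $A$ be the right-angled Artin group of a finite non-empty graph $\Delta$. Then $C^*(A)$ is primitive if and only if $A$ has trivial centre.
\end{theorem}

\begin{proof}
The condition is clearly necessary. If it holds, then $A$ is a direct product of right-angled Artin groups whose graphs have at least two vertices and connected complements. By Theorem \ref{thm:main}, it suffices to show that $A$ is admissible when $\Delta$ itself is such a graph.

Fix a vertex $v$, and let $P$ be the subgroup generated by its neighbours. Then $A$ is an HNN extension with stable letter $v$, in which both associated subgroups equal $P$ and are proper in the base group. The action on the Bass--Serre tree is therefore non-elementary. Choose a walk $v=v_0,v_1,\ldots,v_n=v$ in the complement of $\Delta$ that visits every vertex, and put $g=v_0v_1\cdots v_n$. We show that $P\cap gPg^{-1}=1$, which provides a free segment.

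Suppose that $xg=gy$, where $x$ and $y$ are reduced words in the generators of $P$. Consecutive letters of $g$ do not commute, and $v$ occurs in neither $x$ nor $y$. So both words are reduced, and $gy$ is obtained from $xg$ by swapping adjacent commuting letters. These swaps keep the letters of $g$ in order, between the first and the last occurrence of $v$. Hence the letters of $g$ end up as the first $n+1$ letters of $gy$. Any letter of $x$ must then have passed all of them, so it commutes with every generator. This is impossible, and so $x=1$.
\end{proof}

\begin{theorem}\label{thm:cubulated}
Let $G$ be a hyperbolic group that is not virtually cyclic and that acts properly and cocompactly on a ${\rm CAT}(0)$ cube complex $X$. Then $C^*(G)$ is primitive if and only if $G$ has no non-trivial finite normal subgroup.
\end{theorem}

\begin{proof}
Only sufficiency needs proof. By Agol's theorem \cite{Ag}, $G$ has a torsion-free normal subgroup $N$ of finite index such that $N\backslash X$ is special. In particular, the hyperplanes of $N\backslash X$ are embedded and two-sided. Each of the finitely many $N$-orbits of hyperplanes of $X$ is then dual to a tree, on which $N$ acts with one orbit of edges. The combinatorial distance in $X$ is the sum of the distances in these trees. So one of them, say $T$, has no fixed vertex, and the action on $T$ is minimal.

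The edge stabilizers of $T$ are hyperplane stabilizers, and so they are quasiconvex. Quasiconvex subgroups of hyperbolic groups have finite height \cite{GMRS}. This means that, for some $n$, any $n$ distinct edges have a finite common stabilizer. As $N$ is torsion-free, all segments of length $n$ are free. If $T$ were a line, $N$ would embed in the infinite dihedral group. If $N$ fixed an end, its elliptic elements would fix rays and be trivial, so $N$ would embed in $\Z$. Both are impossible, and hence $N$ is admissible.

By Corollary \ref{cor:tree}, $N$ has trivial centre. Its centralizer in $G$ is thus a finite normal subgroup, and so it is trivial. Theorem \ref{thm:ext} completes the proof.
\end{proof}

\begin{example}
Theorem \ref{thm:cubulated} shows that $C^*(G)$ is primitive when $G$ is the fundamental group of a closed hyperbolic surface, or of a closed hyperbolic $3$-manifold; the latter groups are cubulated by \cite{BW}. Theorem \ref{thm:ext} also applies to $F_n\rtimes_\varphi\Z$, for $n\ge2$, whenever $\varphi$ has infinite order in ${\rm Out}(F_n)$.
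\end{example}

\begin{remark}
The hypothesis on stabilizers cannot be dropped from Corollary \ref{cor:tree}. The group ${\rm SL}_3(\Z)\times F_2$ is ICC and has a non-elementary action on a tree. However, the Kazhdan projection of ${\rm SL}_3(\Z)$ is a non-trivial central projection in its full $C^*$-algebra, which is therefore not primitive.
\end{remark}

\end{document}
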